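\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathscr F}
\newcommand{\Sl}{\mathscr S}
\newcommand{\I}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Square Root Estimates for Dirichlet Forms]{Two-sided Square Root Estimates for Local and Non-local Dirichlet Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be the generator of an arbitrary symmetric Dirichlet form. We show that, for every $1<p<\infty$, the norm $\|L^{1/2}f\|_p$ is determined, up to constants depending only on $p$, by how far the energy of $f$ can be lowered by changing $f$ on a set of given measure. For $1<p\le2$ it follows that an inequality between two Dirichlet forms passes to the $L^p$ norms of their square roots, and that $L^{1/2}$ obeys chain and product rules in $L^p$. For all pure jump forms we also prove the Riesz inequality with a one-sided gradient for $1<p\le2$, and the reverse Riesz inequality for $2\le p<\infty$. No volume, heat kernel or curvature condition is used.
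\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(M,\mu)$ is a $\sigma$-finite measure space and functions are real valued. We write $\|\cdot\|_p$ for the $L^p$ norm, which may be infinite, $\langle\cdot,\cdot\rangle$ for the inner product of $L^2$, and $p'=p/(p-1)$. The letter $C$ denotes absolute constants.

Let $(D,\F)$ be a symmetric Dirichlet form on $L^2(M,\mu)$, with non-negative generator $L$ and semigroup $P_t=e^{-tL}$; see \cite{FOT}. Thus $\F$ is the domain of $L^{1/2}$, and
\[
D(f):=D(f,f)=\|L^{1/2}f\|_2^2 .
\]
The form is of \emph{pure jump type} if
\begin{equation}\label{jump}
D(f)=\frac12\iint (f(x)-f(y))^2\,J(x,dy)\,\mu(dx),\qquad f\in\F,
\end{equation}
for a kernel $J$ such that $J(x,dy)\,\mu(dx)$ is symmetric. In that case the gradient and the vertical Littlewood--Paley function are
\[
|\nabla f|(x)=\Big(\frac12\int (f(x)-f(y))^2J(x,dy)\Big)^{1/2},\qquad
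\mathscr H_\nabla f=\Big(\int_0^\infty|\nabla P_tf|^2\,dt\Big)^{1/2}.
\]
Each measurable function $\rho:M\to[0,\infty]$ also gives a one-sided gradient
\[
|\nabla_\rho f|(x)=\Big(\int_{\{y:\,\rho(y)\le\rho(x)\}}(f(x)-f(y))^2J(x,dy)\Big)^{1/2}.
\]
The choice $\rho=|f|$ is the modified gradient $|\widetilde\nabla f|$ of Li and Wang \cite{LW}.

A main purpose of vertical Littlewood--Paley functions, since the work of Stein \cite{St} and Meyer \cite{Me}, has been to describe $\|L^{1/2}f\|_p$ in terms of the form $D$. The expected description is $\|L^{1/2}f\|_p\asymp\||\nabla f|\|_p$. For general Dirichlet forms it is false for every $p\ne2$; see Remarks \ref{two} and \ref{three}. In this paper we give a description that is always true.

For an arbitrary Dirichlet form and $f\in\F$, put
\[
E_f(s)=\inf\{D(g):\ g\in\F,\ \mu(g\ne f)\le s\},\qquad s\ge0,
\]
and let $\check E_f$ be the greatest convex minorant of $E_f$. The \emph{energy slope} of $f$ is the non-negative, non-increasing, right continuous function $\Sl f$ on $(0,\infty)$ such that
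\begin{equation}\label{slope}
\check E_f(s)=\int_s^\infty \Sl f(r)^2\,dr,\qquad s\ge0 .
\end{equation}
Its existence is checked in Proposition \ref{basic}. For instance, if $D(f)=\int Vf^2\,d\mu$, then $\Sl f$ is the decreasing rearrangement of $V^{1/2}|f|$. Our main result is the following.

\begin{theorem}\label{main}
For every symmetric Dirichlet form, every $1<p<\infty$ and every $f\in\F$,
\[
\frac1{Cp}\,\|L^{1/2}f\|_p\le\|\Sl f\|_{L^p(0,\infty)}\le Cp'\,\|L^{1/2}f\|_p .
\]
In particular, for $1<p<2$ and with constants depending only on $p$,
\[
\|L^{1/2}f\|_p^p\asymp\int_0^\infty\lambda^{p-3}\inf_{g\in\F}\big\{D(g)+\lambda^2\mu(g\ne f)\big\}\,d\lambda .
\]
\end{theorem}

The orders $p$ and $p'$ are optimal (Remark \ref{sharp}). The last integral involves neither the generator nor the semigroup. It is monotone in $D$, and it decreases under contractions of $f$. This gives the next theorem, which does not mention $\Sl$.

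\begin{theorem}\label{comp}
Let $1<p\le2$.
\begin{itemize}
\item[(i)] Let $(D_1,\F_1)$ and $(D_2,\F_2)$ be Dirichlet forms on $L^2(M,\mu)$ with $\F_2\subset\F_1$ and $D_1(f)\le D_2(f)$ for all $f\in\F_2$. Then
\[
\|L_1^{1/2}f\|_p\le Cp'\,\|L_2^{1/2}f\|_p,\qquad f\in\F_2 .
\]
\item[(ii)] For every Dirichlet form, every $f\in\F$ and every Lipschitz function $\phi$ with $\phi(0)=0$,
\[
\|L^{1/2}\phi(f)\|_p\le Cp'\,\|\phi'\|_\infty\|L^{1/2}f\|_p .
\]
\item[(iii)] For every Dirichlet form and all bounded $f_1,f_2\in\F$,
\[
\|L^{1/2}(f_1f_2)\|_p\le Cp'\big(\|f_1\|_\infty\|L^{1/2}f_2\|_p+\|f_2\|_\infty\|L^{1/2}f_1\|_p\big).
\]
\end{itemize}
\end{theorem}

All three assertions fail for every $p>2$ (Remark \ref{three}). For the gradients of a non-local form we obtain the following.

\begin{theorem}\label{riesz}
Let $(D,\F)$ be any Dirichlet form of pure jump type.
\begin{itemize}
\item[(i)] For every $f\in\F$ there is a function $\rho$ such that, for all $\lambda>0$ and $1<p\le2$,
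\[
\mu(|\nabla_\rho f|>\lambda)\le\frac{24}\lambda\|L^{1/2}f\|_1,\qquad
\||\nabla_\rho f|\|_p\le12p'\,\|L^{1/2}f\|_p .
\]
\item[(ii)] For $2\le p<\infty$ and $f\in\F$, we have $\|L^{1/2}f\|_p\le Cp\,\||\nabla f|\|_p$.
\end{itemize}
\end{theorem}

We now recall earlier work, beginning with local forms. The equivalence $\|L^{1/2}f\|_p\asymp\||\nabla f|\|_p$ holds on $\R^n$ with dimension-free constants \cite{St83}, and on manifolds of non-negative Ricci curvature \cite{Ba}. Coulhon and Duong \cite{CD} conjectured that the Riesz inequality $\||\nabla f|\|_p\le C_p\|L^{1/2}f\|_p$ holds for $1<p\le2$ on every complete manifold. R.~Chen, Jiang, Li and Li \cite{CJLL} proved this by extending an obstacle decomposition of Ouyang, Spector and Stockdale \cite{OSS} to sub-Markovian semigroups. Ouhabaz \cite{Ou} treated elliptic and magnetic operators in the same way. See \cite{CDLY,He} for recent work on $p>2$ and on the reverse inequality, and \cite{Mei} for an endpoint theory of general semigroups. For $p<2$, classical upper bounds on $\|L^{1/2}f\|_p$ rest on geometric input, such as doubling and Poincar\'e inequalities \cite{AuC,AT}. Product rules for the powers $L^{\alpha/2}$, $\alpha<1$, were proved under heat kernel bounds in \cite{BCF}, and counterexamples for other ranges of exponents are given in \cite{CR}.

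For non-local forms, the equivalence with the gradient is known for L\'evy processes and group cocycles when $p\ge2$ \cite{Me,JMP}. Junge, Mei and Parcet \cite{JMP} also showed, in that setting, how to split the gradient when $p<2$. Littlewood--Paley estimates were proved for L\'evy processes by Ba\~nuelos, Bogdan and Luks \cite{BBL}. Li and Wang \cite{LW} bounded the square function built on $\widetilde\nabla$, for $1<p\le2$, on metric measure spaces. Gutowski \cite{Gu} gave further extensions and counterexamples. Z.~Wang \cite{Wa} used the obstacle method to obtain weak type estimates for Riesz transforms on normalized graphs. Theorem \ref{riesz}(i) is the analogue of the Coulhon--Duong conjecture for arbitrary jumping kernels, finite or not.

To our knowledge Theorems \ref{main} and \ref{comp} are new for local forms as well. They are not consequences of a weak type $(1,1)$ bound for $L_1^{1/2}L_2^{-1/2}$, since no such bound holds (Remark \ref{weak}). We borrow the decomposition of \cite{OSS,CJLL}. Those papers combine it with the locality of the gradient. Here locality is replaced by an $L^1$ bound for $L^{1/2}u$ when $u$ has small support, and the lower estimate for $\Sl f$ comes from a rearrangement inequality for the form $D$. The definition of $\Sl f$ was suggested by Lusin approximation of Sobolev functions (compare \cite{AuC}), by interpolation with $L^0$ \cite{PS}, and by the oscillation functional of Garsia and Rodemich \cite{GR}.

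Two examples show what the results give in Euclidean space. In the first, the multiplier theorem of Ba\~nuelos and Bogdan \cite{BB} would require an inequality between the L\'evy measures. We need only an inequality between the exponents.

\begin{example}\label{ex1}\it
Let $\psi_1\le\psi_2$ be the characteristic exponents of two symmetric L\'evy processes on $\R^n$. Then $(\psi_1/\psi_2)^{1/2}$, with $0/0=0$, is a Fourier multiplier on $L^p(\R^n)$ for all $1<p<\infty$, of norm at most $C\max\{p,p'\}$.
\end{example}

The second example is the $L^p$ square root problem for jumping kernels with measurable coefficients. The L\'evy measure may be singular and need not have any scaling property.

\begin{example}\label{ex2}\it
Let $\nu\neq0$ be a symmetric L\'evy measure on $\R^n$, and let $a$ be a symmetric Borel function with $\kappa^{-1}\le a\le1$. Let $L$ be the generator of
\[
D(f)=\frac12\iint(f(x+z)-f(x))^2\,a(x,x+z)\,\nu(dz)\,dx
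\]
on its maximal domain, and let $L_0$ correspond to $a=1$. There is $p_0>2$, depending only on $\kappa$, such that
\begin{align*}
\|L^{1/2}f\|_p&\le C_{p}\|L_0^{1/2}f\|_p, &&1<p<\infty,\\
\|L_0^{1/2}f\|_p&\le C_{p,\kappa}\|L^{1/2}f\|_p, &&1<p<p_0,\\
\|\mathscr H_\nabla f\|_p&\le C_{p,\kappa}\|f\|_p, &&2\le p<p_0 .
\end{align*}
The constants depend on neither $n$ nor $\nu$.
\end{example}

Theorem \ref{main} is proved in Section \ref{s2}. Sections \ref{s3} and \ref{s4} deal with the ranges $1<p\le2$ and $2\le p<\infty$, and the examples are verified at the end.

\section{Square root estimates for $1<p<\infty$}\label{s2}

In this section $(D,\F)$ is an arbitrary Dirichlet form. Write $A=L^{1/2}$, so that $D(f,g)=\langle Af,Ag\rangle$. By subordination, $Q_t=e^{-tA}$ is a symmetric sub-Markovian semigroup. Hence $Q_t$ and $\eps(A+\eps)^{-1}$ are contractions on every $L^r$, $1\le r\le\infty$. For $\varphi\in L^2$, the functions $g_\eps=(A+\eps)^{-1}\varphi\in\F$ therefore satisfy
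\begin{equation}\label{approx}
\|Ag_\eps\|_r\le2\|\varphi\|_r,\qquad Ag_\eps\to\Pi\varphi\ \text{ in }L^2\text{ as }\eps\to0,
\end{equation}
where $\Pi$ is the orthogonal projection onto the closure of the range of $A$.

\subsection{Energy slope}
The operator $A$ is not local, but at least half of the mass of $Au$ lies on the support of $u$. This is a form of Kato's inequality.

\begin{lemma}\label{kato}
If $u\in\F$ and $S=\{u\ne0\}$ has finite measure, then
\[
\|Au\|_1\le2\int_S|Au|\,d\mu\le2\mu(S)^{1/2}D(u)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $u\in L^1$ and $\|Q_tu\|_1\le\|u\|_1$. Therefore
\[
\int_{S^c}|u-Q_tu|\,d\mu=\int_{S^c}|Q_tu|\,d\mu\le\int_S(|u|-|Q_tu|)\,d\mu\le\int_S|u-Q_tu|\,d\mu .
\]
Divide by $t$ and let $t\to0$. Since $(u-Q_tu)/t\to Au$ in $L^2$, Fatou's lemma gives $\int_{S^c}|Au|\,d\mu\le\int_S|Au|\,d\mu$. The second inequality is Cauchy--Schwarz.
\end{proof}

The next lemma is a version of the obstacle decomposition of \cite{OSS,CJLL}. We prove it by the method of Brezis and Strauss \cite{BS}, which applies directly to signed functions.

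\begin{lemma}\label{dec}
Let $f\in\F$, $h=Af$ and $\lambda>0$. There is $g\in\F$ such that
\[
\|Ag\|_\infty\le4\lambda,\quad
\mu(g\ne f)\le\frac2\lambda\int(|h|-\lambda)_+\,d\mu,\quad
D(g)\le4\int\min\{h^2,\lambda|h|\}\,d\mu .
\]
\end{lemma}

\begin{proof}
If $|h|\le\lambda$ a.e., take $g=f$. Assume that this is not the case.

(1) Call $\Psi:\R\to\R$ admissible if it is convex, $\Psi'$ is Lipschitz and $\Psi(0)=\Psi'(0)=0$. Jensen's inequality gives $\Psi(Q_tu)\le Q_t\Psi(u)$ for $u\in L^2$. By convexity,
\[
\langle Q_tu-u,\Psi'(u)\rangle\le\int\big(\Psi(Q_tu)-\Psi(u)\big)\,d\mu\le0 .
\]
Dividing by $t$ and letting $t\to0$, we see that
\begin{equation}\label{accr}
\langle Au,\gamma(u)\rangle\ge0
\end{equation}
for all $u\in\F$ and all non-decreasing Lipschitz functions $\gamma$ with $\gamma(0)=0$.

(2) Fix $\eps>0$, and put $w=h+\eps f$ and $\beta_n(r)=\max\{-2\lambda,\min\{nr,2\lambda\}\}$. The map
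\[
u\mapsto(A+\eps+n)^{-1}\big(w+nu-\beta_n(u)\big)
\]
has Lipschitz constant at most $n/(n+\eps)$ on $L^2$. Its fixed point $u_n\in\F$ solves
\[
(A+\eps)u_n+b_n=w,\qquad b_n=\beta_n(u_n).
\]
For admissible $\Psi$, convexity and \eqref{accr} with $\gamma=\Psi'\circ\beta_n$ give
\begin{equation}\label{conv}
\int\big(\Psi(w)-\Psi(b_n)\big)\,d\mu\ge\langle(A+\eps)u_n,\gamma(u_n)\rangle\ge0 .
\end{equation}
In particular $\|b_n\|_2\le\|w\|_2$.

Let $v_n=u_n-b_n/n$. We have $|b_n|\le2\lambda$, and $b_n=2\lambda\operatorname{sgn}v_n$ where $v_n\ne0$. Hence $(b_n-b_m)(v_n-v_m)\ge0$, and
\[
\eps\|u_n-u_m\|_2^2\le-\langle b_n-b_m,u_n-u_m\rangle\le2\|w\|_2^2\Big(\frac1n+\frac1m\Big).
\]
Along a subsequence, $u_n\to u$ in $L^2$ and a.e., and $b_n\to b$ weakly in $L^2$. Then $|b|\le2\lambda$. On $\{u\ne0\}$ we have $b_n\to2\lambda\operatorname{sgn}u$ a.e., so $|b|=2\lambda$ there. By \eqref{conv} and weak lower semicontinuity, $\int\Psi(b)\,d\mu\le\int\Psi(w)\,d\mu$ for all admissible $\Psi$.

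Set $g=f-u=(A+\eps)^{-1}b$. Then $\|Ag\|_\infty\le4\lambda$ by \eqref{approx}, and $D(g)\le\|b\|_2^2$ by the spectral theorem.

(3) Let $\Psi_1,\Psi_2$ be the even admissible functions that equal $(|r|-\lambda)_+^2/(2\lambda)$ and $r^2$, respectively, on $[-2\lambda,2\lambda]$, and are affine on $[2\lambda,\infty)$. By step (2),
\[
\frac\lambda2\,\mu(g\ne f)\le\int\Psi_1(w)\,d\mu,\qquad D(g)\le\int\Psi_2(w)\,d\mu .
\]
As $\eps\to0$, the right sides tend to $\int\Psi_1(h)\,d\mu$ and $\int\Psi_2(h)\,d\mu$. Now
\[
\Psi_1(r)\le(|r|-\lambda)_+,\qquad\Psi_2(r)\le4\min\{r^2,\lambda|r|\},
\]
and both inequalities are strict for $|r|>\lambda$. Since $\mu(|h|>\lambda)>0$, any sufficiently small $\eps$ gives the assertion.
\end{proof}

For $f\in\F$ and $\lambda>0$, define
\[
\Phi_f(\lambda)=\inf_{g\in\F}\big\{D(g)+\lambda^2\mu(g\ne f)\big\}=\inf_{s\ge0}\big\{E_f(s)+\lambda^2s\big\}.
\]

\begin{proposition}\label{basic}
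The function $\Sl f$ in \eqref{slope} exists, $\|\Sl f\|_2^2=D(f)$, and
\begin{equation}\label{Phi}
\Phi_f(\lambda)=\inf_{s\ge0}\big\{\check E_f(s)+\lambda^2s\big\}=\int_0^\infty\min\{\Sl f(r)^2,\lambda^2\}\,dr .
\end{equation}
\end{proposition}

\begin{proof}
Let $h=Af$, and let $v\in\F$ satisfy $\mu(v\ne0)\le s$. By Lemma \ref{kato},
\[
|D(f,v)|=|\langle h,Av\rangle|\le\big(\|h\I_{\{|h|>\lambda\}}\|_2+2\lambda\sqrt s\,\big)D(v)^{1/2}.
\]
Expanding $D(f-v)$ and minimizing over $D(v)$, we get
\begin{equation}\label{save}
E_f(s)\ge D(f)-\big(\|h\I_{\{|h|>\lambda\}}\|_2+2\lambda\sqrt s\,\big)^2,\qquad s,\lambda>0 .
\end{equation}
Thus $E_f(0+)=D(f)$. Letting $\lambda\to0$ in Lemma \ref{dec} shows that $E_f(\infty)=0$.

The convex function $\check E_f$ is non-negative and tends to $0$ at infinity, so it is non-increasing. For each $r>0$ it lies above the line $s\mapsto E_f(r)(1-s/r)$. Hence $\check E_f(0+)=\check E_f(0)=D(f)$. We may therefore take $-(\Sl f)^2$ to be the right derivative of $\check E_f$.

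The first equality in \eqref{Phi} holds because $E_f$ and $\check E_f$ have the same affine minorants. The second holds because $\Sl f$ is non-increasing.
\end{proof}

We shall use the elementary identities, valid for $a\ge0$,
\begin{equation}\label{elem}
a^p=\frac{p\,|2-p|}2\times
\begin{cases}
\int_0^\infty\lambda^{p-3}\min\{a^2,\lambda^2\}\,d\lambda,&0<p<2,\\[1mm]
\int_0^\infty\lambda^{p-3}\big(a^2-\min\{a^2,\lambda^2\}\big)\,d\lambda,&p>2.
\end{cases}
\end{equation}
Together with \eqref{Phi}, the first one gives
\begin{equation}\label{lusin}
\|\Sl f\|_p^p=\frac{p(2-p)}2\int_0^\infty\lambda^{p-3}\Phi_f(\lambda)\,d\lambda,\qquad1<p<2 .
\end{equation}

\subsection{Boundedness of the energy slope}
Below, $|\cdot|$ applied to a subset of $(0,\infty)$ is Lebesgue measure.

\begin{proposition}\label{upper}
For $f\in\F$ and $\lambda>0$,
\begin{equation}\label{dist}
|\{\Sl f>14\lambda\}|\le\frac4\lambda\int(|Af|-\lambda)_+\,d\mu .
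\end{equation}
Consequently $\|\Sl f\|_p\le56p'\|Af\|_p$ for $1<p<\infty$.
\end{proposition}

\begin{proof}
Take $g$ from Lemma \ref{dec}, and let $s_0=\mu(g\ne f)$. Since $|Ag|\le4\lambda$, inequality \eqref{save} for $g$ at level $4\lambda$ gives
\[
E_f(s)\ge E_g(s+s_0)\ge D(g)-64\lambda^2(s+s_0),\qquad s\ge0 .
\]
The right side is affine in $s$, so it is also a lower bound for $\check E_f(s)$. On the other hand, $\check E_f(s_0)\le E_f(s_0)\le D(g)$. Hence, for $s>s_0$,
\[
(s-s_0)\,\Sl f(s)^2\le\check E_f(s_0)-\check E_f(s)\le64\lambda^2(s+s_0).
\]
If $s>2s_0$, this yields $\Sl f(s)^2\le192\lambda^2<(14\lambda)^2$. So the left side of \eqref{dist} is at most $2s_0$, and \eqref{dist} follows from Lemma \ref{dec}.

Integrating \eqref{dist} against $p\lambda^{p-1}\,d\lambda$, we obtain
\[
14^{-p}\|\Sl f\|_p^p\le\frac4{p-1}\|Af\|_p^p\le(4p')^p\|Af\|_p^p .\qedhere
\]
\end{proof}

\subsection{The reverse inequality}
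Energy slopes satisfy an analogue of the Hardy--Littlewood rearrangement inequality.

\begin{proposition}\label{HL}
For all $f_1,f_2\in\F$,
\[
|D(f_1,f_2)|\le16\int_0^\infty\Sl f_1(r)\,\Sl f_2(r)\,dr .
\]
\end{proposition}

\begin{proof}
(1) We first bound the increments of $E_f$ itself. We claim that
\begin{equation}\label{incr}
E_f(s)-E_f(t)\le t\,\Sl f(r)^2,\qquad0<r<s<t .
\end{equation}
Let $\lambda>\Sl f(r)$. For $\sigma\ge s$, \eqref{slope} and \eqref{Phi} give
\begin{align*}
E_f(\sigma)+\lambda^2\sigma&\ge\check E_f(r)+\lambda^2r+\int_r^\sigma\big(\lambda^2-\Sl f(\tau)^2\big)\,d\tau\\
&\ge\Phi_f(\lambda)+(s-r)\big(\lambda^2-\Sl f(r)^2\big).
\end{align*}
So $\Phi_f(\lambda)$ is the infimum of $E_f(\sigma)+\lambda^2\sigma$ over $\sigma<s$ alone. Since $E_f$ is non-increasing,
\[
E_f(s)\le\Phi_f(\lambda)\le E_f(t)+\lambda^2t .
\]
Letting $\lambda$ decrease to $\Sl f(r)$ proves \eqref{incr}.

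(2) Fix $\eta>0$. For $i=1,2$ and $k\in\mathbb Z$, choose $u_{i,k}\in\F$ with
\[
\mu(u_{i,k}\ne0)\le2^k,\qquad D(f_i-u_{i,k})\le E_{f_i}(2^k)+\eta^24^{-|k|}.
\]
The sets $\Omega_k=\bigcup_{j\le k}(\{u_{1,j}\ne0\}\cup\{u_{2,j}\ne0\})$ increase, and $\mu(\Omega_k)\le2^{k+2}$. Let $\Pi_k$ be the orthogonal projection in $L^2$ onto the closure of
\[
\{Au:\ u\in\F,\ u=0\text{ a.e.\ outside }\Omega_k\}.
\]
These projections increase with $k$. With $h_i=Af_i$ we have
\begin{equation}\label{sand}
E_{f_i}(2^{k+2})\le\|h_i-\Pi_kh_i\|_2^2\le E_{f_i}(2^k)+\eta^24^{-|k|}.
\end{equation}
Recall that $E_{f_i}(\infty)=0$ and $E_{f_i}(0+)=\|h_i\|_2^2$. Hence $\Pi_kh_i\to h_i$ as $k\to\infty$, and $\Pi_kh_i\to0$ as $k\to-\infty$. Writing $\Delta_k=\Pi_{k+1}-\Pi_k$, we get by orthogonality
\[
D(f_1,f_2)=\sum_{k\in\mathbb Z}\langle\Delta_kh_1,\Delta_kh_2\rangle .
\]
Put $a_{i,k}=2^{(k+3)/2}\inf_{r<2^k}\Sl f_i(r)$. By \eqref{sand} and \eqref{incr},
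\[
\|\Delta_kh_i\|_2^2\le E_{f_i}(2^k)-E_{f_i}(2^{k+3})+\eta^24^{-|k|}\le(a_{i,k}+\eta2^{-|k|})^2 .
\]
Comparison with the integrals over $(2^{k-1},2^k)$ gives
\[
\sum_ka_{1,k}a_{2,k}\le16\int_0^\infty\Sl f_1\,\Sl f_2\,dr,\qquad\sum_ka_{i,k}^2\le16D(f_i).
\]
The assertion follows on letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
The upper bound is Proposition \ref{upper}. For the lower bound, let $\varphi\in L^2\cap L^{p'}$ and $g_\eps=(A+\eps)^{-1}\varphi$. By Proposition \ref{HL}, Proposition \ref{upper} with exponent $p'$, and \eqref{approx},
\[
|\langle Af,Ag_\eps\rangle|\le16\|\Sl f\|_p\|\Sl g_\eps\|_{p'}\le Cp\,\|\Sl f\|_p\|\varphi\|_{p'} .
\]
As $\eps\to0$, the left side tends to $|\langle Af,\varphi\rangle|$. Taking the supremum over $\varphi$ proves the lower bound. The last assertion of the theorem follows from \eqref{lusin}.
\end{proof}

\begin{remark}\label{sharp}
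Let $D(f)=\int|\nabla f|^2\,d\mu$ on a Riemannian manifold. Since $\nabla g=\nabla f$ a.e.\ on $\{g=f\}$, we have $\int\min\{|\nabla f|^2,\lambda^2\}\,d\mu\le\Phi_f(\lambda)$. By \eqref{Phi} and \eqref{elem},
\[
\||\nabla f|\|_p\le\|\Sl f\|_p\quad(p\le2),\qquad\|\Sl f\|_p\le\||\nabla f|\|_p\quad(p\ge2).
\]
So Theorem \ref{main} contains the $L^p$ statement of \cite{CJLL}. On $\R$, the norm of the Hilbert transform has order $\max\{p,p'\}$. Hence the order $p'$ as $p\to1$ and the order $p$ as $p\to\infty$ cannot be improved.
\end{remark}

\section{Square root estimates for $1<p\le2$}\label{s3}

\subsection{Comparison of forms and the chain rule}
The following principle applies to non-linear maps between different spaces.

\begin{proposition}\label{extra}
For $i=1,2$, let $(D_i,\F_i)$ be a Dirichlet form on $L^2(M_i,\mu_i)$. Let $a,b>0$, and let $T:\F_2\to\F_1$ be any map such that
\[
D_1(Tg)\le aD_2(g),\qquad\mu_1(Tf\ne Tg)\le b\,\mu_2(f\ne g),\qquad f,g\in\F_2 .
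\]
Then, for $1<p\le2$ and $f\in\F_2$,
\[
\|L_1^{1/2}Tf\|_{L^p(\mu_1)}\le Cp'\,a^{1/2}\,b^{1/p-1/2}\,\|L_2^{1/2}f\|_{L^p(\mu_2)} .
\]
\end{proposition}

\begin{proof}
The case $p=2$ is the hypothesis. Let $p<2$. Using the functions $Tg$ as competitors, we find that $\Phi_{Tf}(\lambda)\le a\,\Phi_f(\lambda\sqrt{b/a})$, each side being computed for its own form. By \eqref{lusin},
\[
\|\Sl(Tf)\|_p^p\le a^{p/2}b^{1-p/2}\|\Sl f\|_p^p .
\]
Now apply the lower bound of Theorem \ref{main} to $D_1$ and the upper bound to $D_2$.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{comp}$]
Part (i) is Proposition \ref{extra} with $Tf=f$. Part (ii) is the case $Tf=\phi(f)$, because $D(\phi(g))\le\|\phi'\|_\infty^2D(g)$.

For (iii) we may assume that $\|f_1\|_\infty=\|f_2\|_\infty=1$. In the definition of $\Phi_{f_i}$ it is enough to use competitors with $|g_i|\le1$, since truncation increases neither $D(g_i)$ nor the set $\{g_i\ne f_i\}$. For such functions, $g_1g_2\in\F$ and $D(g_1g_2)\le2D(g_1)+2D(g_2)$; see \cite[Theorem 1.4.2]{FOT}. This settles $p=2$, and it shows that
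\[
\Phi_{f_1f_2}\le2\Phi_{f_1}+2\Phi_{f_2}.
\]
For $p<2$ we conclude by \eqref{lusin} and Theorem \ref{main}.
\end{proof}

\begin{remark}
(1) The functions $f\in\F\cap L^p$ with $Af\in L^p$ are those in $(1+A)^{-1}(L^2\cap L^p)$. They form a core for the realization of $A$ in $L^p$. So comparable Dirichlet forms have square roots with the same domain in $L^p$, $1<p\le2$.

(2) For $0<\alpha<1$, the operator $L^\alpha$ generates a Dirichlet form, and $L_1\le L_2$ implies $L_1^\alpha\le L_2^\alpha$ by the Heinz inequality. Hence Theorem \ref{comp} holds for all the powers $L^{\alpha/2}$, $0<\alpha\le1$.

(3) Let $L=-\operatorname{div}(a\nabla)$ on $\R^n$, where $a$ is a measurable symmetric matrix with $\kappa^{-1}\le a\le1$. Theorem \ref{comp}(i) and \cite{St83} give $\|L^{1/2}f\|_p\asymp\||\nabla f|\|_p$ for $1<p\le2$. This equivalence is due to Auscher and Tchamitchian \cite{AT}, but here the constants depend only on $p$ and $\kappa$.

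(4) By Proposition \ref{extra}, the reverse Riesz inequality $\|L^{1/2}f\|_p\le C_p\||\nabla f|\|_p$, $1<p\le2$, is preserved under bi-Lipschitz changes of the metric on any Riemannian manifold.
\end{remark}

\begin{remark}\label{weak}
Theorem \ref{comp}(i) has no weak type $(1,1)$ version. Let $\mu$ be the standard Gaussian measure, $D_1$ the variance and $D_2(f)=\int|\nabla f|^2d\mu$. Then $D_1\le D_2$, and $L_1^{1/2}L_2^{-1/2}$ is a Gaussian Riesz potential. This operator is not of weak type $(1,1)$; see \cite{GMST}.
\end{remark}

\subsection{Boundedness of the Riesz transform}
Assume now \eqref{jump}. We assign each jump to the endpoint that stays longer in the exceptional sets of Lemma \ref{dec} as the level rises.

\begin{proof}[Proof of Theorem $\ref{riesz}${\rm(i)}]
Let $h=Af$ and $I(\lambda)=\int\min\{h^2,\lambda|h|\}\,d\mu$. For $k\in\mathbb Z$, let $g_k$ be given by Lemma \ref{dec} with $\lambda=2^k$. Define
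\[
\rho(x)=\sup\{2^k:\ g_k(x)\ne f(x)\},\qquad\sup\emptyset=0 .
\]
Since $\lambda\int(|h|-\lambda)_+\,d\mu\le I(\lambda)$, we have
\[
\mu(\rho\ge2^k)\le\sum_{j\ge k}2^{1-j}\int(|h|-2^k)_+\,d\mu\le4^{1-k}I(2^k).
\]
If $\rho(y)\le\rho(x)<2^k$, then $f$ and $g_k$ agree at both $x$ and $y$. Therefore
\[
\int_{\{\rho<2^k\}}|\nabla_\rho f|^2\,d\mu\le2D(g_k)\le8I(2^k).
\]
These two bounds give $\int\min\{|\nabla_\rho f|^2,4^k\}\,d\mu\le12I(2^k)$. Choosing $k$ with $\lambda\le2^k<2\lambda$, we obtain
\begin{equation}\label{mod}
\int\min\{|\nabla_\rho f|^2,\lambda^2\}\,d\mu\le24I(\lambda),\qquad\lambda>0 .
\end{equation}
The weak type bound follows because $I(\lambda)\le\lambda\|h\|_1$. For $1<p<2$,
\[
\int_0^\infty\lambda^{p-3}I(\lambda)\,d\lambda=\frac{\|h\|_p^p}{(p-1)(2-p)} .
\]
So \eqref{elem} and \eqref{mod} give $\||\nabla_\rho f|\|_p^p\le12p'\|h\|_p^p$. Finally, $\||\nabla_\rho f|\|_2^2\le2D(f)$.
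\end{proof}

\begin{remark}\label{two}
For $p<2$ one cannot replace $|\nabla_\rho f|$ by $|\nabla f|$, or by $|\widetilde\nabla f|$. Let $M=\{0,1\}$ with masses $\eps\le1$ and $1$. Let $D(f)=(f(1)-f(0))^2$ and $f(x)=x$. Then $|\widetilde\nabla f|(1)=\sqrt2\,|\nabla f|(1)=1$. But $L^{1/2}=(1+\eps^{-1})^{-1/2}L$, so $\|L^{1/2}f\|_p^p\le2\eps^{1-p/2}$, which tends to $0$ with $\eps$.
\end{remark}

\section{Square root estimates for $2\le p<\infty$}\label{s4}

Throughout this section the forms are of pure jump type. Let $\mathcal H$ be the Hilbert space of antisymmetric functions in $L^2(M\times M,\frac12J(x,dy)\mu(dx))$. For $F\in\mathcal H$ and $f\in\F$, put
\[
[F](x)=\Big(\frac12\int F(x,y)^2J(x,dy)\Big)^{1/2},\qquad df(x,y)=f(x)-f(y).
\]
Then $\|F\|_{\mathcal H}=\|[F]\|_2$ and $[df]=|\nabla f|$. The Riesz transform is the partial isometry $R:L^2\to\mathcal H$ defined by $RAf=df$ and $R=0$ on the kernel of $A$. We have $R^*df=Af$, so the next proposition contains Theorem \ref{riesz}(ii).

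\begin{proposition}\label{adj}
For $2\le p<\infty$ and $F\in\mathcal H$, we have $\|R^*F\|_p\le Cp\,\|[F]\|_p$.
\end{proposition}

\begin{proof}
Let $g\in\F$, and let $\rho$ be associated with $g$ by Theorem \ref{riesz}(i). The function $|F\,dg|$ is symmetric, so
\begin{align*}
|\langle R^*F,Ag\rangle|=|\langle F,dg\rangle_{\mathcal H}|&\le\iint_{\{\rho(y)\le\rho(x)\}}|F\,dg|\,J(x,dy)\,\mu(dx)\\
&\le\sqrt2\int[F]\,|\nabla_\rho g|\,d\mu\le Cp\,\|[F]\|_p\|Ag\|_{p'} .
\end{align*}
Take $g=(A+\eps)^{-1}\varphi$ with $\varphi\in L^2\cap L^{p'}$. Then use \eqref{approx} and $\Pi R^*=R^*$.
\end{proof}

The opposite inequality is
\begin{equation}\tag{$R_p$}
\||\nabla f|\|_p\le K\|L^{1/2}f\|_p,\qquad f\in\F .
\end{equation}
By \eqref{approx} and Fatou's lemma, it implies
\begin{equation}\label{Rb}
\|[R\varphi]\|_p\le2K\|\varphi\|_p,\qquad\varphi\in L^2 .
\end{equation}
We also recall the horizontal Littlewood--Paley--Stein inequality
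\begin{equation}\label{LP}
\Big\|\Big(\int_0^\infty|AP_t\varphi|^2\,dt\Big)^{1/2}\Big\|_p\le C_p\|\varphi\|_p,\qquad1<p<\infty .
\end{equation}
It holds for every symmetric sub-Markovian semigroup, by \cite{Co} and \cite[Corollary 6.7]{CDMY}. By Khintchine's inequality it extends to Hilbert space valued $\varphi$.

Although $(R_p)$ can fail for all $p>2$, its validity for some $p>2$ is stable under bounded measurable changes of the kernel. The proof combines Meyers' perturbation argument \cite{My} with Theorem \ref{comp}(i), which takes the place of heat kernel estimates.

\begin{theorem}\label{stable}
Let $(D_0,\F)$ have jumping kernel $J_0$ and satisfy $(R_q)$ with constant $K$ for some $q>2$. Let $(D,\F)$ have jumping kernel $a(x,y)J_0(x,dy)$, where $a$ is symmetric and $\kappa^{-1}\le a\le1$. There is $p_0=p_0(q,K,\kappa)>2$ such that, for $2\le p<p_0$ and $f\in\F$,
\[
\|L^{1/2}f\|_p\asymp\||\nabla f|\|_p\asymp\|L_0^{1/2}f\|_p,
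\]
and $\mathscr H_\nabla$ is bounded on $L^p$. The constants depend only on $p,q,K$ and $\kappa$.
\end{theorem}

\begin{proof}
We may assume that $\kappa>1$ and $2<p<q$. In steps (1) and (2), $\mathcal H$, $[\,\cdot\,]$, $A_0$ and $R_0$ refer to $D_0$. We write $\lesssim$ for inequalities with constants as in the statement.

(1) For $F\in\mathcal H$ and $\lambda>0$, let
\[
F_\lambda(x,y)=F(x,y)\,\I_{\{[F](x)\le\lambda,\ [F](y)\le\lambda\}} .
\]
This function is antisymmetric, and
\[
[F_\lambda]\le[F]\I_{\{[F]\le\lambda\}},\qquad\|[F-F_\lambda]\|_2^2\le2\int_{\{[F]>\lambda\}}[F]^2\,d\mu .
\]
With this splitting, the usual proof of the Marcinkiewicz theorem applies to operators on $\mathcal H$, for the norms $\|[\,\cdot\,]\|_r$, $2\le r\le q$.

Let $TF=R_0R_0^*((1-a)F)$. The norm of $T$ is at most $1-\kappa^{-1}$ for $r=2$. By \eqref{Rb} and Proposition \ref{adj}, it is at most $CqK$ for $r=q$. Hence
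\[
\|[T^nF]\|_p\le C_{p,q}\big((1-\kappa^{-1})^{1-\theta}(CqK)^\theta\big)^n\|[F]\|_p,\qquad\frac1p=\frac{1-\theta}2+\frac\theta q .
\]
Choose $p_0\in(2,q)$ so that these bounds are summable in $n$ whenever $p<p_0$.

(2) Let $U$ be the contraction of $L^2$ defined by $UA_0v=Av$ and $U=0$ on the kernel of $A_0$. By Theorem \ref{comp}(i) and \eqref{approx}, $U$ is bounded on $L^{p'}$. So $U^*$ is bounded on $L^p$. For $f,v\in\F$,
\[
\langle R_0^*(a\,df),A_0v\rangle=D(f,v)=\langle U^*Af,A_0v\rangle .
\]
Both $R_0^*$ and $U^*$ take values in the closure of the range of $A_0$. Hence $R_0^*(a\,df)=U^*Af$, and
\[
df=R_0R_0^*df=T(df)+R_0U^*Af .
\]
It follows that $df=\sum_{n\ge0}T^nR_0U^*Af$ in $\mathcal H$. By interpolation, $\|[R_0\varphi]\|_p\lesssim\|\varphi\|_p$. Step (1) now gives $\|[df]\|_p\lesssim\|Af\|_p$.

Since $|\nabla f|\le[df]\le\sqrt\kappa\,|\nabla f|$, the form $D$ satisfies $(R_p)$, and so does $D_0$. The reverse inequalities are Theorem \ref{riesz}(ii).

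(3) From now on $R$ and $[\,\cdot\,]$ refer to $D$. Let $\epsilon_j$ be independent random signs. By Jensen's inequality, \eqref{Rb} and Khintchine's inequality,
\[
\Big\|\Big(\sum_j[R\varphi_j]^2\Big)^{1/2}\Big\|_p^p\le\mathbb E\Big\|\Big[R\sum_j\epsilon_j\varphi_j\Big]\Big\|_p^p\lesssim\Big\|\Big(\sum_j\varphi_j^2\Big)^{1/2}\Big\|_p^p .
\]
Averaging over dyadic intervals and using Fatou's lemma, we may replace the sums by integrals in $t$. Take $\varphi_t=AP_tf$ with $f\in L^2\cap L^p$. Then $[R\varphi_t]=|\nabla P_tf|$, and \eqref{LP} gives $\|\mathscr H_\nabla f\|_p\lesssim\|f\|_p$.
\end{proof}

\begin{remark}\label{three}
Fix $p>2$. Let $M=\{-1,0,1\}$ with masses $1,\eps,1$, where $\eps\le1$, and let
\[
D(f)=(f(1)-f(0))^2+(f(0)-f(-1))^2 .
\]
The function $f(x)=x$ satisfies $Lf=f$, so $\|L^{1/2}f\|_p=\|f\|_p=2^{1/p}$. On the other hand, $|\nabla f|(0)=\sqrt2\,\mathscr H_\nabla f(0)=\eps^{-1/2}$. The $L^p$ norms of $|\nabla f|$ and $\mathscr H_\nabla f$ are thus at least of order $\eps^{1/p-1/2}$, which is unbounded. So $(R_p)$ and the bound for $\mathscr H_\nabla$ need a structural hypothesis; compare \cite{Gu}. The argument for $p>2$ in \cite[Lemma 3.3]{LW} commutes $P_t$ with the jumps, which is legitimate for L\'evy processes but not in general.

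The same example shows that Theorem \ref{comp} fails for $p>2$. Obtain $D_1$ by multiplying the first term of $D$ by $\theta\in(0,1)$. Then $L_1f(0)=(1-\theta)/\eps$. Also $|f|=f^2$ and $L|f|(0)=-2/\eps$. Both $L$ and $L_1$ have norm at most $4/\eps$ on $L^p$. The formula $L^{1/2}=(4\pi)^{-1/2}\int_0^\infty(I-P_t)t^{-3/2}dt$ then bounds the norms of their square roots by $C\eps^{-1/2}$. Hence $\|L_1^{1/2}f\|_p$ and $\|L^{1/2}|f|\|_p$ are at least of order $\eps^{1/p-1/2}$. A disjoint union over $\eps=1/n$ gives all these failures on a single space.
\end{remark}

We finish with the two examples.

\begin{proof}[Proof of Example $\ref{ex1}$]
Let $D_i$ be the Dirichlet form of the process with exponent $\psi_i$. By Plancherel's theorem, $\F_2\subset\F_1$ and $D_1\le D_2$. The operator $U$ with symbol $(\psi_1/\psi_2)^{1/2}$ satisfies $UL_2^{1/2}=L_1^{1/2}$ on $\F_2$, and it vanishes on the kernel of $L_2$. By Theorem \ref{comp}(i) and \eqref{approx}, its norm on $L^p$ is at most $Cp'$ for $1<p\le2$. Since $U$ is self-adjoint, the case $p>2$ follows by duality.
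\end{proof}

\begin{proof}[Proof of Example $\ref{ex2}$]
For $1<p\le2$ the two square root estimates follow from Theorem \ref{comp}(i), because $\kappa^{-1}D_0\le D\le D_0$.

For $p>2$ we use the known fact that $D_0$ satisfies $(R_q)$ for every $q\ge2$, with a constant depending only on $q$ \cite{Me,JMP}. We recall an argument, following \cite{Me,BBL}, to make the uniformity clear. In it $P_t$, $A$ and $\nabla$ refer to $D_0$.

Let $X$ be the L\'evy process started at $0$, and let $\varphi\in C_c^\infty(\R^n)$. By It\^o's formula, $M_t^x=P_{T-t}\varphi(x+X_t)$ is a martingale with predictable bracket
\[
\langle M^x\rangle_T=2\int_0^T|\nabla P_{T-t}\varphi|^2(x+X_t)\,dt .
\]
For $q\ge2$, Burkholder's inequality gives $\mathbb E\int\langle M^x\rangle_T^{q/2}dx\le C_q\|\varphi\|_q^q$. Replace $x$ by $x-X_T$ in the integral and apply Jensen's inequality. This yields
\[
\int\Big(2\int_0^TP_t\big(|\nabla P_t\varphi|^2\big)\,dt\Big)^{q/2}dx\le C_q\|\varphi\|_q^q .
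\]
By translation invariance, $|\nabla P_{2t}\varphi|^2\le P_t(|\nabla P_t\varphi|^2)$. Letting $T\to\infty$, we get $\|\mathscr H_\nabla\varphi\|_q\le C_q\|\varphi\|_q$. By density this holds on $L^2\cap L^q$.

Since $\nu\ne0$, the operator $A$ is injective on $L^2$. Hence $\langle F,G\rangle=2\int_0^\infty\langle AP_tF,AP_tG\rangle\,dt$ for Hilbert space valued $F,G\in L^2$, and by duality \eqref{LP} can be reversed. Apply the reversed inequality to $F(x)=f(x)-f(x+\cdot)\in L^2(\nu/2)$. The result is
\[
\||\nabla f|\|_q\le C_q\|\mathscr H_\nabla(Af)\|_q\le C_q'\|Af\|_q,
\]
which is $(R_q)$ for $D_0$.

The gradient of $D$ is dominated by that of $D_0$. So Theorem \ref{riesz}(ii) and $(R_p)$ for $D_0$ give the first estimate of the example for all $p>2$. The other two follow from Theorem \ref{stable} with $q=4$.
\end{proof}

\end{document}
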